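\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\Sym}{\mathrm{Sym}}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\title[Coregular points and the parameters of eggs]{Generalised quadrangles with a coregular point, and the parameters of eggs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a point of a finite thick generalised quadrangle is a translation point as soon as all lines through it are regular, and that the quadrangle then has order $(s,s)$ or $(s,s^2)$ for some prime power $s$. It follows that the finite thick generalised quadrangles in which every line is regular are precisely the quadrics $Q(4,q)$ and $Q^-(5,q)$. We also show that $\PG(2n+m-1,q)$ contains an egg of $(n-1)$-spaces only if $m=n$ or $m=2n$, that is, only for the parameters supplied by conics and elliptic quadrics. This removes the remaining cases in a theorem of Payne and Thas.
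\end{abstract}

\maketitle

%SECTION
\section{Introduction}

A non-degenerate conic in $\PG(2,q)$ has $q+1$ points, no three of which are collinear, and a single tangent at each of them. For $q$ odd, every other point of the plane therefore lies on zero or two tangents. These incidence properties underlie the classification of nets of conics of rank one by Lavrauw, Popiel and Sheekey \cite{LPS}, where the two kinds of points give rise to orbits that have no counterpart over $\mathbb{C}$. Conversely, one may ask how much is determined by incidence properties alone, when no equations are given. The model answers, for $q$ odd, are Segre's theorem that ovals are conics \cite{Segre} and the theorem of Barlotti and Panella that ovoids are elliptic quadrics \cite{Barlotti,Panella}. We leave nets aside and settle two problems of this converse kind. In the first, points are replaced by subspaces. In the second, there is no ambient space at all.

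An {\em egg} $O(n,m,q)$ is a set of $q^m+1$ subspaces of dimension $n-1$ in $\PG(2n+m-1,q)$ such that any three span a $(3n-1)$-space, and each lies in an $(n+m-1)$-space, its {\em tangent space}, which is disjoint from all the others. Field reduction of a conic in $\PG(2,q^n)$ gives an egg with $m=n$, and field reduction of an elliptic quadric in $\PG(3,q^n)$ gives one with $m=2n$. Payne and Thas \cite[8.7.2]{PT} showed that if $m\ne n$ then $ma=n(a+1)$ for an odd integer $a$, and that $a=1$ when $q$ is even. The cases $a\ge3$ with $q$ odd were left undecided, the smallest being a set of $q^4+1$ planes in $\PG(9,q)$. Accounts of the subject may be found in \cite{HT,LP,TTVM}.

\begin{theorem}\label{thm:eggs}
Let $q$ be a prime power and let $n,m\ge 1$. An egg $O(n,m,q)$ exists if and only if $m=n$ or $m=2n$.
\end{theorem}

Eggs are equivalent to {\em translation generalised quadrangles} \cite[8.7.1]{PT}. A point of a generalised quadrangle is a {\em translation point} if some abelian group of collineations fixes every line through it and acts regularly on the points not collinear with it. The conic and the elliptic quadric yield the quadrangles formed by the points and lines of the parabolic quadric $Q(4,q)$ and of the elliptic quadric $Q^-(5,q)$.

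On either of these quadrics, two disjoint lines lie in a hyperbolic quadric of a solid, which is a grid. In an arbitrary quadrangle of order $(s,t)$, a line is {\em regular} if it lies in an $(s+1)\times(s+1)$ grid with each line disjoint from it, and a point is {\em coregular} if all lines through it are regular. Translation points are coregular. Our main result is the converse, in which no collineation is assumed to exist and nothing is assumed about $s$ and $t$ beyond thickness.

\begin{theorem}\label{mainthm}
Let $\cS$ be a finite generalised quadrangle of order $(s,t)$ with $s,t\ge2$. Every coregular point of $\cS$ is a translation point. If $\cS$ has such a point, then $s$ is a prime power and $t\in\{s,s^2\}$.
\end{theorem}

Benson \cite{Benson} proved in 1970 that a quadrangle of order $(s,s)$ with all lines regular is isomorphic to $Q(4,s)$. For $s\neq t$, the characterisations of $Q^-(5,q)$ by regularity of lines that are known to us all need further hypotheses (see Section~\ref{sec:regular}). Theorem~\ref{mainthm} shows that none is necessary.

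\begin{cor}\label{maincor}
For a finite generalised quadrangle $\cS$ of order $(s,t)$ with $s,t\ge2$, the following are equivalent:
\begin{itemize}
\item[(i)] every line of $\cS$ is regular;
\item[(ii)] $\cS$ has two non-collinear coregular points;
\item[(iii)] $s$ is a prime power and $\cS$ is isomorphic to $Q(4,s)$ or $Q^-(5,s)$.
\end{itemize}
\end{cor}

Dually, the symplectic quadrangles $W(q)$ and the Hermitian surfaces $H(3,q^2)$ are the only finite thick generalised quadrangles in which every point is regular. The proofs of Theorems~\ref{thm:eggs} and~\ref{mainthm} are self-contained. Corollary~\ref{maincor} also uses the classification of finite half Moufang quadrangles \cite{FS,TPVM}, which is independent of the classification of finite simple groups. We determine the parameters of eggs, but do not classify the eggs with $m=n$ or $m=2n$.

Section~\ref{sec:prelims} describes the grids attached to a coregular point. In Section~\ref{sec:cover} we cover the points not collinear with it by a Hamming graph. The covering group turns out to be a $p$-group, and this produces a non-trivial symmetry about each line through the point. In Section~\ref{sec:symmetries} we obtain all the remaining symmetries by factorising products of those already found. Section~\ref{sec:eggs} contains the proof of Theorem~\ref{thm:eggs}, which can be read on its own, and finishes the proof of Theorem~\ref{mainthm}. In Section~\ref{sec:regular} we prove Corollary~\ref{maincor} and relate our results and methods to earlier work.

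%SECTION
\section{Preliminaries}\label{sec:prelims}

The material in this section is elementary, and we include proofs to fix the notation. The standard reference is \cite{PT}.

%SUBSECTION
\subsection{Generalised quadrangles}
In a {\em generalised quadrangle of order $(s,t)$}, every line has $s+1$ points, every point is on $t+1$ lines, two points are on at most one line, and a point $x$ not on a line $L$ is collinear with exactly one point of $L$, the {\em projection} of $x$ on $L$. In particular there are no triangles: three pairwise concurrent lines have a common point.

If $L$ and $M$ are disjoint lines then projection is a bijection between them, so exactly $s+1$ lines meet both. The line $L$ is regular if, for every such $M$, these $s+1$ lines have $s+1$ common transversals.

%SUBSECTION
\subsection{The points opposite a coregular point}
Until the end of Section~\ref{sec:symmetries}, $\cS$ is a finite generalised quadrangle of order $(s,t)$, $s,t\ge2$, with a coregular point $\infty$. Let $L_i$, $i\in I=\{0,\dots,t\}$, be the lines through $\infty$, and let $\Omega$ be the set of $s^2t$ points not collinear with $\infty$.

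A line not through $\infty$ meets exactly one $L_i$, and its other $s$ points lie in $\Omega$. We call this set of $s$ points an {\em $i$-line}, and $i$ its {\em direction}. Each $a\in\Omega$ lies on exactly one $i$-line $\ell_i(a)$ for each $i\in I$. Write $\rho_i(a)$ for the projection of $a$ on $L_i$. The map $\rho_i$ is constant on $i$-lines, and for $j\ne i$ it takes each $j$-line bijectively to $L_i\setminus\{\infty\}$.

\begin{lemma}\label{lem:grids}
Let $a\in\Omega$, and let $i,j,k\in I$ be distinct.
\begin{itemize}
\item[(i)] The set $\cG_{ij}(a)$ of points that can be reached from $a$ along $i$-lines and $j$-lines has size $s^2$. It is a union of $s$ $i$-lines and also of $s$ $j$-lines, and each of the former meets each of the latter.
\item[(ii)] A $k$-line meets $\cG_{ij}(a)$ in at most one point, and $\cG_{ij}(a)\cap\cG_{ik}(a)=\ell_i(a)$.
\item[(iii)] The union of the sets $\cG_{il}(a)$, $l\ne i$, has $s+ts(s-1)$ points, and contains every $b\in\Omega$ with $\rho_i(b)\ne\rho_i(a)$.
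\item[(iv)] The collinearity graph on $\Omega$ is connected.
\end{itemize}
\end{lemma}

\begin{proof}
The line $M$ of $\cS$ containing $\ell_j(a)$ is disjoint from $L_i$, so $L_i$ and $M$ lie in one ruling of an $(s+1)\times(s+1)$ grid. The other ruling contains $L_j$. Deleting the points of $L_i\cup L_j$ gives (i).

If $b\in\cG_{ij}(a)\setminus\ell_i(a)$, then the unique line through $b$ meeting $\ell_i(a)$ has direction $j$. Thus $b\notin\cG_{ik}(a)$, and in particular $b\notin\ell_k(a)$. Since $a$ may be replaced by any point of $\cG_{ij}(a)$, this proves (ii), and the count in (iii) follows. If $\rho_i(b)\ne\rho_i(a)$ then $b$ is collinear with a point of $\ell_i(a)$, along a line of some direction $l\neq i$, and so $b\in\cG_{il}(a)$.

Finally, by (iii) every connected component has more than $s^2t/2$ points, which gives (iv).
\end{proof}

The sets $\cG_{ij}(a)$ are called {\em $(i,j)$-grids}. For given $i\neq j$ there are $t$ of them, and they partition $\Omega$.

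\begin{lemma}\label{lem:design}
Fix distinct $j,k\in I$. For $l\notin\{j,k\}$, call two $(j,k)$-grids {\em $l$-related} if some $l$-line meets both.
\begin{itemize}
\item[(i)] This is an equivalence relation with classes of size $s$. In particular, $s\le t$.
\item[(ii)] For distinct $(j,k)$-grids $A$ and $B$, the set $\Delta(A,B)$ of those $l$ for which they are $l$-related has size $s-1$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $a\in A$ and that $\ell_l(a)$ meets $B$ in $b$. If $a'\in\ell_j(a)$, then $\ell_l(a')$ meets $\ell_j(b)\subseteq B$ inside $\cG_{jl}(a)$. The same holds with $k$ in place of $j$. Hence every $l$-line meeting $A$ meets $B$. Part (i) follows, because an $l$-line meets exactly $s$ of the $(j,k)$-grids by Lemma~\ref{lem:grids}(ii).

For (ii), fix $a\in A$. The map $\rho_j$ takes $s$ different values on the $j$-lines of $B$. The one with value $\rho_j(a)$ contains no point collinear with $a$, and each of the others contains exactly one. These $s-1$ points are joined to $a$ by lines whose directions differ from $j$ and $k$, and differ from each other by Lemma~\ref{lem:grids}(ii).
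\end{proof}

%SUBSECTION
\subsection{Symmetries}
Let $W$ be the group of all permutations of $\Omega$ that map $i$-lines to $i$-lines for every $i\in I$. Let $C_i$ be the kernel of the action of $W$ on the set of $i$-lines, a normal subgroup of $W$.

\begin{lemma}\label{lem:sym}
Every element of $W$ extends to a collineation of $\cS$ fixing each line through $\infty$. The group $C_i$ is semiregular on $\Omega$, and its order divides $s$.
\end{lemma}

\begin{proof}
Two distinct $i$-lines have the same value of $\rho_i$ if and only if no point of one is collinear with a point of the other. Hence $W$ acts on each $L_i\setminus\{\infty\}$ compatibly with $\rho_i$, and this defines the extension.

Suppose that $g\in C_i$ fixes $a\in\Omega$. For $j\ne i$, it fixes $\ell_j(a)$, and does so pointwise because it fixes every $i$-line. Choose distinct $j,k\ne i$ and $c\in\ell_j(a)\setminus\{a\}$. By the same argument, $g$ fixes pointwise the line of $\cS$ containing $\ell_k(c)$. This line is disjoint from the line containing $\ell_i(a)$, so by projection $g$ fixes $\ell_i(a)$ pointwise too. Thus $g$ fixes all neighbours of $a$, and $g=1$ by Lemma~\ref{lem:grids}(iv). The last assertion holds because $C_i$ acts on each $i$-line.
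\end{proof}

The extension of an element of $C_i$ fixes every line meeting $L_i$. Such a collineation is called a {\em symmetry} about $L_i$.

%SECTION
\section{A covering of $\Omega$ by a Hamming graph}\label{sec:cover}

Let $Y$ be a set of size $s$, and let $J\subseteq I$. For $j\in J$, a {\em $j$-line} of $Y^J$ is a set of $s$ tuples which agree outside coordinate $j$. Two tuples are {\em adjacent} if they differ in exactly one coordinate.

\begin{definition}
A map $\pi:Y^J\to\Omega$ is a {\em chart} if, for every $j\in J$, it takes each $j$-line of $Y^J$ bijectively to a $j$-line of $\Omega$.
\end{definition}

By Lemma~\ref{lem:grids}(i), a chart takes the $s^2$ tuples that agree with $x$ outside two coordinates $i,j$ bijectively to $\cG_{ij}(\pi(x))$.

\begin{lemma}\label{lem:chart}
There is a chart $\pi:Y^I\to\Omega$, and every such chart is surjective. Two charts on $Y^I$ that agree at some tuple and at all of its neighbours are equal.
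\end{lemma}

\begin{proof}
We add one coordinate at a time, starting from $J=\emptyset$. Let $\pi$ be a chart on $Y^J$, let $i\notin J$, and put $M_x=\ell_i(\pi(x))$ for $x\in Y^J$. If $x,x'$ lie on a $j$-line, then $M_x$ and $M_{x'}$ lie in one $(i,j)$-grid. Let $\tau_{xx'}:M_x\to M_{x'}$ be the bijection defined by the $j$-lines of this grid. Clearly
\begin{equation}\label{eq:line}
\tau_{x'x''}\tau_{xx'}=\tau_{xx''}\quad\text{if $x,x',x''$ lie on one line.}
\end{equation}

Now let $x',x''$ be obtained from $x$ by changing distinct coordinates $j,k$ respectively, and let $x'''$ be obtained by making both changes. We claim that
\begin{equation}\label{eq:square}
\tau_{x'x'''}\tau_{xx'}=\tau_{x''x'''}\tau_{xx''}.
\end{equation}
Take $a\in M_x$, and put $b=\tau_{xx'}(a)$ and $c=\tau_{xx''}(a)$. The two sides of \eqref{eq:square} send $a$ to the points in which $M_{x'''}$ meets $\ell_k(b)$ and $\ell_j(c)$, respectively. The lines $\ell_k(b)$ and $\ell_j(c)$ also meet each other, inside $\cG_{jk}(a)$. As there are no triangles, the three lines have a common point, proving the claim.

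Using \eqref{eq:square}, we may reorder the steps of a path in $Y^J$ according to the coordinate being changed. Using \eqref{eq:line}, we may then merge the steps in each coordinate. Hence the composite of the maps $\tau$ along a path depends only on its ends. Fix $x_0\in Y^J$ and a bijection $\beta:Y\to M_{x_0}$, and let $\tau_x:M_{x_0}\to M_x$ be this composite. Define
\[
\pi'(x,y)=\tau_x(\beta(y)),\qquad x\in Y^J,\ y\in Y.
\]
For fixed $x$ this is a bijection onto $M_x$. If $y$ is fixed and $x$ runs through a $j$-line, then $M_x$ runs through the $i$-lines of an $(i,j)$-grid, and $\pi'(x,y)$ runs through one $j$-line of that grid. Thus $\pi'$ is a chart on $Y^{J\cup\{i\}}$.

The image of a chart on $Y^I$ contains all neighbours of each of its points, so it is $\Omega$ by Lemma~\ref{lem:grids}(iv). Finally, for $x,x',x'',x'''$ as above, any chart satisfies $\{\pi(x''')\}=\ell_k(\pi(x'))\cap\ell_j(\pi(x''))$. Uniqueness follows by induction on the Hamming distance from the given tuple.
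\end{proof}

Fix a chart $\pi:Y^I\to\Omega$. The group $\Sym(Y)^I$ acts coordinatewise on $Y^I$, and we set
\[
\Gamma=\{g\in\Sym(Y)^I:\pi\circ g=\pi\}.
\]

\begin{lemma}\label{lem:deck}
The group $\Gamma$ acts regularly on each fibre of $\pi$. In particular, $|\Gamma|=s^{t-1}/t$.
\end{lemma}

\begin{proof}
Suppose that $\pi(x)=\pi(x')$. For each $i$, the $i$-lines through $x$ and $x'$ are both mapped bijectively to $\ell_i(\pi(x))$. Hence there is a unique $g\in\Sym(Y)^I$ such that $g(x)=x'$ and $\pi\circ g$ agrees with $\pi$ on every line through $x$. Since $\pi\circ g$ is a chart, Lemma~\ref{lem:chart} gives $g\in\Gamma$. Therefore $|\Gamma|=|Y^I|/|\Omega|=s^{t+1}/(s^2t)$.
\end{proof}

\begin{prop}\label{prop:primepower}
The integers $s$ and $t$ are powers of one prime $p$, and $C_i$ is a non-trivial $p$-group for every $i\in I$.
\end{prop}

\begin{proof}
Let $p$ be a prime divisor of $s$, and let $s_p$ and $t_p$ be the largest powers of $p$ dividing $s$ and $t$. A Sylow $p$-subgroup $P$ of $\Gamma$ has order $s_p^{\,t-1}/t_p$. Since $\binom{s}{s_p}$ is prime to $p$, the action of $P$ on coordinate $i$ preserves some subset $Y_i\subseteq Y$ of size $s_p$. The group $P$ is semiregular on $H=\prod_{i\in I}Y_i$, so it has exactly $s_p^2t_p$ orbits on $H$.

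Fix $x\in H$, and consider the tuples of $H$ which differ from $x$ in at most one of the coordinates $1,\dots,t$, coordinate $0$ being arbitrary. There are $s_p(1+t(s_p-1))$ of them. They have distinct images under $\pi$, because the grids $\cG_{0j}(\pi(x))$ meet pairwise in $\ell_0(\pi(x))$. They therefore lie in distinct $P$-orbits, and so
\[
t(s_p-1)<s_pt_p\le 2(s_p-1)t_p.
\]
Hence $t<2t_p$, which means that $t=t_p$. This holds for every prime divisor $p$ of $s$, and $t>1$, so there is only one such prime.

It follows that $\Gamma$ is a $p$-group. Its projection to coordinate $i$ lies in a Sylow $p$-subgroup of $\Sym(Y)$, and the latter is non-trivial because $p$ divides $s$. Let $z\ne1$ belong to the centre of this Sylow subgroup, and let $z$ act on $Y^I$ in coordinate $i$ only. Then $z$ commutes with $\Gamma$, so by Lemma~\ref{lem:deck} it induces a permutation of $\Omega$. For every $j$, each $j$-line of $\Omega$ is the image of a $j$-line of $Y^I$, so this permutation lies in $W$ and fixes every $i$-line. It is non-trivial because $\pi$ is injective on $i$-lines. Thus $C_i\ne1$, and $C_i$ is a $p$-group by Lemma~\ref{lem:sym}.
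\end{proof}

%SECTION
\section{Symmetries about the lines through a coregular point}\label{sec:symmetries}

We now show that $|C_i|=s$ for all $i$. The first two lemmas construct symmetries from other elements of $W$. Throughout, $p$ is the prime of Proposition~\ref{prop:primepower}.

%SUBSECTION
\subsection{Collineations fixing a grid}

\begin{lemma}\label{lem:allgrids}
If an element $v\in W$ of $p$-power order fixes one $(j,k)$-grid, then it fixes every $(j,k)$-grid.
\end{lemma}

\begin{proof}
Let $\cF$ be the set of $(j,k)$-grids fixed by $v$. Since $|\cF|\equiv t\equiv0\pmod p$, we may choose distinct $A_0,A_1\in\cF$. Suppose that some $(j,k)$-grid is not fixed.

Let $B\notin\cF$ and $A\in\cF$. If $A$ is $l$-related to $B$ then it is also $l$-related to $vB$. Thus $\Delta(A,B)\subseteq\Delta(B,vB)$, and Lemma~\ref{lem:design}(ii) gives
\begin{equation}\label{eq:Delta}
\Delta(A,B)=\Delta(B,vB)\quad\text{for all $A\in\cF$ and $B\notin\cF$.}
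\end{equation}
In particular, for $l\in\Delta(B,vB)$ the $l$-class of $B$ contains $\cF$, so $|\cF|<s$. Consequently, for every $l\notin\{j,k\}$, the $l$-class of $A_0$ contains some grid $B\notin\cF$. By \eqref{eq:Delta}, that class also contains $A_1$. Hence $t-1=|\Delta(A_0,A_1)|=s-1$.

It remains to treat the case $s=t$. Form an incidence structure whose points are the $s^2$ $j$-lines, and whose lines are the $(j,l)$-grids, $l\ne j$, together with the fibres of $\rho_j$. Each line has $s$ points, and by Lemma~\ref{lem:grids} two points lie on exactly one line. This is therefore an affine plane of order $s$, and $v$ induces a collineation $\bar v$ of it preserving every parallel class.

If $\bar v$ fixes a point then, having $p$-power order, it fixes at least two, and so $\bar v=1$. Otherwise any two fixed lines are parallel. Moreover, every point $P$ lies on a fixed line, namely the line joining $P$ to $\bar vP$. Since $A_0$ is fixed, these are precisely the lines parallel to $A_0$. In either case all $(j,k)$-grids are fixed, a contradiction.
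\end{proof}

\begin{lemma}\label{lem:factor}
Suppose that $v\in W$ fixes every $(j,k)$-grid. For $a\in\Omega$, let $x(a)$ be the common point of $\ell_j(a)$ and $\ell_k(va)$. Then $x\in C_j$ and $x^{-1}v\in C_k$.
\end{lemma}

\begin{proof}
Identify a point of a $(j,k)$-grid with the pair consisting of its $j$-line and its $k$-line. Then $x$ acts trivially on the first component and as $v$ on the second. So $x$ is a permutation of $\Omega$ that fixes each $j$-line and permutes the $k$-lines as $v$ does.

Let $l\notin\{j,k\}$. A $(j,l)$-grid is a union of $j$-lines, so it is fixed by $x$. A $(k,l)$-grid is a union of $k$-lines, so it has the same image under $x$ as under $v$, which is again a $(k,l)$-grid. By Lemma~\ref{lem:grids}(ii),
\[
x(\ell_l(a))=x\big(\cG_{jl}(a)\cap\cG_{kl}(a)\big)=\cG_{jl}(xa)\cap\cG_{kl}(xa)=\ell_l(xa).
\]
Hence $x\in W$, and both assertions follow.
\end{proof}

%SUBSECTION
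\subsection{The group generated by the symmetries}
Let $G$ be the group generated by all the $C_i$. As a product of normal $p$-subgroups of $W$, it is a $p$-group. Fix a $G$-orbit $O\subseteq\Omega$.

\begin{lemma}\label{lem:convex}
Every $j$-line meeting $O$ does so in exactly $|C_j|$ points. A point of $\Omega\setminus O$ lies on at most one line meeting $O$.
\end{lemma}

\begin{proof}
Let $a,b\in O$ lie in a common $(j,k)$-grid, and write $b=va$ with $v\in G$. Then $v$ fixes this grid. By Lemmas~\ref{lem:allgrids} and~\ref{lem:factor}, the common point of $\ell_j(a)$ and $\ell_k(b)$ belongs to the $C_j$-orbit of $a$, and hence to $O$. This proves the second assertion. Taking $b\in\ell_j(a)$ shows that $C_j$ is transitive on $O\cap\ell_j(a)$, so the first assertion follows from Lemma~\ref{lem:sym}.
\end{proof}

\begin{prop}\label{prop:full}
We have $O=\Omega$, and $|C_i|=s$ for all $i\in I$.
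\end{prop}

\begin{proof}
By Proposition~\ref{prop:primepower}, we may choose $z_i\in C_i\setminus\{1\}$ for every $i$. Fix $a\in O$.

We first show that $|C_j|=s$ for some $j$. For each $i$, the $i$-lines meeting $O$ form a $G$-orbit, so their number is a power of $p$. They include $\ell_i(a)$ and the lines $\ell_i(z_ka)$, $k\ne i$, which are distinct by Lemma~\ref{lem:grids}(ii). There are thus more than $t$ of them, and hence at least $pt$. Suppose that $|C_i|\le s/p$ for all $i$. Counting the points outside $O$ on lines meeting $O$, we obtain from Lemma~\ref{lem:convex} that
\[
s^2t>|\Omega\setminus O|\ge(t+1)\cdot pt\cdot\Big(s-\frac sp\Big)\ge(t+1)ts.
\]
This contradicts $s\le t$.

Fix $j$ with $|C_j|=s$, so that $O$ is a union of $j$-lines. Suppose that $|C_i|<s$ for some $i$, and take $b\in\ell_i(a)\setminus O$ and $k\notin\{i,j\}$. The points $z_ka$ and $z_iz_ka$ are distinct points of one $i$-line, so one of them, say $e$, satisfies $\rho_j(e)\ne\rho_j(b)$. Then $b$ is collinear with a point $f$ of $\ell_j(e)\subseteq O$. By Lemma~\ref{lem:convex}, $f\in\ell_i(a)$. But $e\in\cG_{ik}(a)\setminus\ell_i(a)$, so the line $\ell_j(e)$ meets $\cG_{ik}(a)$ in the two points $e$ and $f$, contrary to Lemma~\ref{lem:grids}(ii).

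Hence $|C_i|=s$ for all $i$, and $O=\Omega$ by Lemma~\ref{lem:grids}(iv).
\end{proof}

The next step is known \cite[8.3.1]{PT}, but the lemmas above give a short proof.

\begin{prop}\label{prop:translation}
The group $G$ is abelian and acts regularly on $\Omega$. Thus $\infty$ is a translation point.
\end{prop}

\begin{proof}
For $i\ne j$, the normal subgroups $C_i$ and $C_j$ intersect trivially, so they commute. It suffices to show that each $C_i$ is abelian, since a transitive abelian permutation group is regular. This is clear if $s=2$, so assume that $s\ge3$.

Let $x\in C_i$, and choose distinct $j,k\ne i$ and $a\in\Omega$. As $y$ runs through $C_j$, the point $xya$ runs through a $j$-line, so there is some $y\ne1$ with $\rho_k(xya)\ne\rho_k(a)$. By Lemma~\ref{lem:grids}(iii), $xy$ fixes $\cG_{kl}(a)$ for some $l\ne k$. Lemmas~\ref{lem:allgrids} and~\ref{lem:factor} give $xy\in C_kC_l$. If $l=i$ then $y\in C_iC_k$, so $\ell_j(a)$ meets $\cG_{ik}(a)$ in both $a$ and $ya$, which is impossible. Hence $x\in C_kC_lC_j$ with $j,k,l\ne i$, and $x$ centralises $C_i$.
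\end{proof}

%SECTION
\section{The parameters of an egg}\label{sec:eggs}

In this section $V$ is an abelian $p$-group of order $s^2t$, written additively, where $s,t\ge2$. We assume that $V$ has subgroups $X_i\le T_i$ of orders $s$ and $st$, for $0\le i\le t$, such that
\begin{enumerate}
\item[(E1)] the sum $X_i+X_j+X_k$ is direct whenever $i,j,k$ are distinct, and
\item[(E2)] $V=T_i\oplus X_j$ whenever $i\ne j$.
\end{enumerate}
An egg $O(n,m,q)$ and its tangent spaces give such a system in $V=\bF_q^{2n+m}$, with $s=q^n$ and $t=q^m$.

\begin{prop}\label{prop:parameters}
Under these assumptions, $t=s$ or $t=s^2$.
\end{prop}

By (E1) we have $s\le t$, so $r=t/s$ is a power of $p$. We assume from now on that $r>1$, and must show that $r=s$. Note that $r+1$ is at least $3$ and is prime to $p$.

%SUBSECTION
\subsection{Tangent characters}
For a non-trivial complex character $\chi$ of $V$, let $N(\chi)$ be the number of $i$ such that $\chi$ is trivial on $X_i$. Call $\chi$ {\em tangent} if it is trivial on some $T_i$. For an egg, the following lemma is the known distribution of its elements among hyperplanes \cite[8.7.2]{PT}.

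\begin{lemma}\label{lem:hyperplanes}
If $\chi$ is tangent then $N(\chi)=1$. Otherwise $N(\chi)\in\{0,r+1\}$.
\end{lemma}

\begin{proof}
Suppose that $\chi$ is trivial on $X_i$. By (E1) and (E2), the sets $(X_i+X_j)\setminus X_i$, $j\ne i$, are disjoint from each other and from $T_i$. They contain $t(s^2-s)=|V\setminus T_i|$ elements in all, so they partition $V\setminus T_i$. Summing $\chi$ over $V$ gives
\[
0=\sum_{v\in T_i}\chi(v)+s^2(N(\chi)-1)-st.
\]
The sum over $T_i$ equals $st$ or $0$ according to whether or not $\chi$ is trivial on $T_i$, and then $N(\chi)=1$ or $r+1$ respectively.
\end{proof}

Write $X=X_0$ and $T=T_0$. Let $T^\perp$ be the group of the $s$ characters of $V$ that are trivial on $T$, which we also regard as characters of $V/T$. For a coset $y\in V/T$ and $1\le k\le t$, let $u_k(y)$ be the unique element of $X_k\cap y$, and put
\[
S_y(\chi)=\sum_{k=1}^t\chi(u_k(y)).
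\]

\begin{lemma}\label{lem:extension}
We have $t\equiv1\pmod{r+1}$. Every character of $T$ that is non-trivial on $X$ has exactly one tangent extension $\chi$ to $V$. For this extension there is a subset $D\subseteq T^\perp\setminus\{1\}$ of size $(t-1)/(r+1)$ such that
\begin{equation}\label{eq:S}
S_y(\chi)=1+(r+1)\sum_{\omega\in D}\overline{\omega(y)}\qquad\text{for all }y\in V/T.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi$ be any extension. The extensions are then the characters $\chi\omega$ with $\omega\in T^\perp$. None is trivial on $X$, and for each $k\ge1$ exactly one is trivial on $X_k$, by (E2). If this is $\chi\omega$, then $\chi(u_k(y))=\overline{\omega(y)}$. Therefore
\begin{equation}\label{eq:SN}
\sum_{\omega\in T^\perp}N(\chi\omega)=t\qquad\text{and}\qquad S_y(\chi)=\sum_{\omega\in T^\perp}N(\chi\omega)\,\overline{\omega(y)}.
\end{equation}
Since $r+1$ does not divide $t$, Lemma~\ref{lem:hyperplanes} shows that some extension is tangent.

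There are $st-t$ characters of $T$ that are non-trivial on $X$. A tangent character that is non-trivial on $X$ is trivial on $T_k$ for some $k\ge1$, so there are at most $t(s-1)$ such characters. The tangent extension is therefore always unique. Taking it as $\chi$ and setting $D=\{\omega:N(\chi\omega)=r+1\}$, we obtain the remaining assertions from \eqref{eq:SN}.
\end{proof}

%SUBSECTION
\subsection{Differences in a coset of a tangent space}

\begin{lemma}\label{lem:flat}
If $y\in V/T$ is non-zero and $\chi$ is non-trivial on $X$, then $|S_y(\chi)|^2=t$.
\end{lemma}

\begin{proof}
Write $u_k=u_k(y)$. For $v\in T$, let $f(v)$ be the number of pairs $(k,l)$ with $u_k-u_l=v$, and define
\[
f_0(v)=\begin{cases}t&\text{if }v=0,\\0&\text{if }v\in X\setminus\{0\},\\ r&\text{if }v\in T\setminus X.\end{cases}
\]
We show that $g=f-f_0$ is zero. The $u_k$ are non-zero, so by (E1) they are distinct modulo $X$, and hence represent all $t$ cosets of $X$ in $y$. It follows that $f=f_0$ on $X$, and that $f$ has sum $t=rs$ on every coset of $X$ in $T$. Thus $g$ vanishes on $X$ and has sum zero on every coset of $X$.

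For a character $\psi$ of $T$, write $\hat g(\psi)=\sum_{v\in T}g(v)\psi(v)$. If $\psi$ is trivial on $X$ then $\hat g(\psi)=0$. Otherwise
\begin{equation}\label{eq:ghat}
\hat g(\psi)=|S_y(\chi)|^2-t
\end{equation}
for every extension $\chi$ of $\psi$. Choosing the tangent extension, we see from Lemma~\ref{lem:extension} that $\hat g(\psi)/(r+1)$ is an algebraic integer. By Fourier inversion, so is the rational number $st\,g(v)/(r+1)$ for each $v\in T$. As $r+1$ is prime to $st$, it divides $g(v)$.

On the other hand, $g(v)\ge-r$ because $f(v)\ge0$. Hence $g(v)\ge0$ for all $v$. Since $g$ has sum zero, $g=0$, and the lemma follows from \eqref{eq:ghat}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:parameters}]
Fix $\chi$ and $D$ as in Lemma~\ref{lem:extension}. Let $\delta$ and $d$ be the characteristic functions of $\{1\}$ and $D$ on $T^\perp$, and put
\[
h=\delta+(r+1)d,\qquad R(\eta)=\sum_{\omega\in T^\perp}h(\omega)h(\omega\eta).
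\]
By \eqref{eq:S} and Lemma~\ref{lem:flat},
\[
\sum_{\eta\in T^\perp}R(\eta)\,\overline{\eta(y)}=|S_y(\chi)|^2=t
\]
for every non-zero $y\in V/T$. Hence $R-t\delta$ is a constant function. For $\eta\ne1$ we have
\[
R(\eta)=(r+1)\big(d(\eta)+d(\eta^{-1})\big)+(r+1)^2\sum_{\omega\in T^\perp}d(\omega)d(\omega\eta),
\]
so the residue of $d(\eta)+d(\eta^{-1})$ modulo $r+1$ does not depend on $\eta\ne1$. This quantity lies in $\{0,1,2\}$ and $r+1\ge3$, so it has a constant value $e$. Summing over $\eta\neq1$ gives
\[
e(s-1)=2|D|=\frac{2(rs-1)}{r+1}.
\]
The right-hand side exceeds $s-1$, because $2(rs-1)-(r+1)(s-1)=(r-1)(s+1)>0$. Therefore $e=2$ and $rs-1=(r+1)(s-1)$, that is, $r=s$.
\end{proof}

Proposition~\ref{prop:parameters}, together with the examples obtained by field reduction, proves Theorem~\ref{thm:eggs}.

\begin{proof}[Proof of Theorem~\ref{mainthm}]
By Propositions~\ref{prop:primepower} and~\ref{prop:translation}, it remains to show that $t\in\{s,s^2\}$. Fix $a\in\Omega$. Take $V=G$ and $X_i=C_i$, and let $T_i$ be the stabiliser of $\rho_i(a)$ in $G$, which contains $X_i$. For $j\ne i$, the group $C_j$ acts regularly on $\ell_j(a)$, and hence on $L_i\setminus\{\infty\}$. This gives $|T_i|=st$ and (E2). Condition (E1) follows from Lemma~\ref{lem:grids}(i) and (ii). Now apply Proposition~\ref{prop:parameters}.
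\end{proof}

%SECTION
\section{Quadrangles in which every line is regular}\label{sec:regular}

%SUBSECTION
\subsection{Proof of Corollary~\ref{maincor}}
We use the following combination of the theorem of Thas, Payne and Van Maldeghem \cite{TPVM} that finite half Moufang quadrangles are Moufang with the theorem of Fong and Seitz \cite{FS}.

\begin{theorem}[\cite{FS,TPVM}]\label{thm:moufang}
Let $\cS$ be a finite generalised quadrangle of order $(s,t)$ with $s,t\ge2$. Suppose that, for every line $L$, all distinct points $x,y$ on $L$ and every line $M\ne L$ through $x$, the group of collineations fixing all points of $L$ and all lines through $x$ or $y$ is transitive on $M\setminus\{x\}$. Then $\cS$ or its dual is isomorphic to $Q(4,q)$, $Q^-(5,q)$ or $H(4,q^2)$ for some prime power $q$.
\end{theorem}

We noted in the introduction that (iii) implies (i), and clearly (i) implies (ii).

Assume (ii). Call a point {\em good} if it is coregular and is non-collinear with some coregular point. If $x$ is good then it is a translation point by Theorem~\ref{mainthm}, so every point not collinear with $x$ is good. If $x'\neq x$ is collinear with $x$, take a third point on the line $xx'$, and a point $x''$ collinear with it but not on that line. Then $x''$ is collinear with neither $x$ nor $x'$, so $x''$ and hence $x'$ are good. Thus all points are coregular, which is (i).

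Assume (i). Given $L,x,y,M$ as in Theorem~\ref{thm:moufang}, apply Proposition~\ref{prop:full} with $\infty=y$ and $L_i=L$. The group $C_i$ consists of symmetries about $L$ and is transitive on $M\setminus\{x\}$, so Theorem~\ref{thm:moufang} applies. The three quadrangles listed there have orders $(q,q)$, $(q,q^2)$ and $(q^2,q^3)$. Since $t\in\{s,s^2\}$, it follows that $\cS$ is $Q(4,s)$, its dual $W(s)$, or $Q^-(5,s)$. The lines of $W(s)$ are regular only if $s$ is even, and in that case $W(s)\cong Q(4,s)$ \cite[3.2.1 and 3.3.1]{PT}. This proves (iii). \qed

\begin{remark}
When $s$ is prime, one coregular point suffices. By Theorem~\ref{mainthm}, the quadrangle then arises from an oval of $\PG(2,s)$ or an ovoid of $\PG(3,s)$. This is a conic or an elliptic quadric, and so the quadrangle is $Q(4,s)$ or $Q^-(5,s)$; see \cite[Section~8.7]{PT}.
\end{remark}

%SUBSECTION
\subsection{Comparison with earlier work}
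For $s=t$, the implication (i)$\Rightarrow$(iii) is Benson's theorem \cite{Benson}. For general orders, Ronan \cite{Ronan} characterised $Q(4,q)$ and $Q^-(5,q)$ by a closure condition on quadrilaterals in perspective from a line. Thas and Van Maldeghem \cite{TVM} obtained characterisations from regularity under the additional assumption that the associated dual nets satisfy the axiom of Veblen. Other results with supplementary hypotheses are collected in \cite[Chapter~5]{PT}. In our proof, the only closure property needed beyond the grids is \eqref{eq:square}, which holds automatically. The first symmetries come instead from finiteness, through the centre of a $p$-group.

Several of our tools have precedents. Coverings by hypercubes and Hamming graphs are familiar in the theory of distance-regular graphs; see \cite[Section~4.3]{BCN} and Nomura \cite{Nomura}. The count in Proposition~\ref{prop:primepower} is in the spirit of Frohardt's argument \cite{Frohardt} with Sylow subgroups of an elation group. Here it is applied to the covering group $\Gamma$, before any collineation is known to exist. The use of a congruence to obtain exact intersection numbers in Lemma~\ref{lem:flat} was suggested by the work of Bagchi, Brouwer and Wilbrink \cite{BBW}, who used binary codes to show that if one point of a quadrangle of order $(s,s)$, $s$ odd, is antiregular then all points are. Their situation corresponds to $r=1$, and the modulus $r+1=2$ is then the number of tangents through an external point of a conic. For $r>1$ the modulus separates the three values $0,1,2$ in the last step of the proof of Proposition~\ref{prop:parameters}, and this excludes the parameters left open in \cite[8.7.2]{PT}.

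\end{document}
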